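\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tcl}{\widetilde{\operatorname{cl}}{}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ord}{{\operatorname{ord}}}
\newcommand{\U}{\mathsf{U}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
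\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Jannsen's cycle class map modulo torsion]{On the kernel of Jannsen's cycle class map modulo torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over every finitely generated field of Kronecker dimension at least $4$, in any characteristic, we construct a cycle of infinite order on a smooth projective variety whose class in continuous \'etale cohomology is zero. This answers questions of Jannsen and of Kahn. Under the conjectures of Tate and Beilinson the bound is optimal: they imply that the cycle class map has torsion kernel for all smooth varieties over fields of Kronecker dimension at most $3$.
\end{abstract}
\subjclass[2020]{14C25, 14F20, 11F33}
\keywords{Continuous \'etale cohomology, cycle class map, Hida theory}
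\maketitle

\tableofcontents

\section{Introduction}

\subsection{Two cycle class maps} Let $K$ be a finitely generated field, $l$ a prime invertible in $K$ and $V$ a smooth $K$-variety. The cycle class map $\cl^n_V$ with values in continuous \'etale cohomology \cite{jann} is a composition
\[CH^n(V)\otimes \Z_l\xrightarrow{\tcl^n_V}\tilde H^{2n}(V,\Z_l(n))\xrightarrow{\gamma^n_V}H^{2n}(V,\Z_l(n)),\]
where the ``tame'' group in the middle is the direct limit of the continuous cohomology of the models of $V$ of finite type over $\Z[1/l]$ \cite[\S 11]{jann2}.

Jannsen asked whether $\cl^n_V\otimes\Q$ is injective when $V$ is projective \cite[Question 2.8]{jann3}. Nonzero torsion cycles in $\Ker\cl^n_V$ were found by Scavia--Suzuki, Alexandrou--Schreieder and Colliot-Th\'el\`ene--Scavia \cite{ss,as,cts}, but these do not bear on the question itself. In the positive direction, Kahn proved that in characteristic $p$ the Tate--Beilinson conjecture forces the kernel of the \emph{tame} map $\tcl^n_V$ to have finite exponent \cite[Th. 5.1]{kahn}. He left three problems open: whether $\cl^n_V\otimes \Q$ and $\tcl^n_V\otimes\Q$ can have different kernels for a projective $V$ (loc.\ cit., Question 1.1), whether his theorem holds for $\cl^n_V$ when $V$ is open (Rem. 5.7), and which conjectures would give a similar result in characteristic $0$ (\S 5.7).

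\subsection{Results} Write $\dim K$ for the Kronecker dimension of $K$, that is, its transcendence degree over the prime field, increased by $1$ in characteristic $0$. Our main result is unconditional. It answers Jannsen's question negatively and Kahn's Question 1.1 positively.

\begin{thm}\label{tA} Suppose that $\dim K\ge 4$. There exist a smooth projective geometrically connected $K$-variety $X$, an integer $n$ and a cycle $z\in CH^n(X)$ such that $\cl^n_X(z)=0$ while $\tcl^n_X(z)$, hence $z$, has infinite order.
\end{thm}

To state the converse, let $k_0$ be the prime field of $K$ and put $e=\dim k_0\in\{0,1\}$. Let $\Fil^\bullet$ be the Hochschild--Serre filtration. We denote by $\mathrm{TB}(k_0)$ the conjunction of the following conjectures, for all smooth projective $k_0$-varieties $P$ and all $n$:
\begin{itemize}
\item[(i)] $CH^n(P)\otimes\Q_l\to H^{2n}(\bar P,\Q_l(n))^{G_{k_0}}$ is surjective;
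\item[(ii)] $G_{k_0}$ acts semi-simply on $H^*(\bar P,\Q_l)$;
\item[(iii)] $CH^n(P)\otimes\Q_l\to H^{2n}(P,\Q_l(n))/\Fil^{e+1}$ is injective.
\end{itemize}
For $k_0=\F_p$ they follow from the Tate--Beilinson conjecture of \cite[\S 5.1]{kahn}, see \cite[Th. 2.9]{tate} and \cite[\S 5.4]{kahn}. For $k_0=\Q$, (iii) is the conjecture of Beilinson and Bloch that the $l$-adic Abel--Jacobi map is injective, taken with $\Q_l$-coefficients as in \cite[Conj. 5.3]{bk}.

\begin{thm}\label{tB} Assume $\mathrm{TB}(k_0)$, and let $V$ be any smooth $K$-variety.\\
a) The kernel of $\tcl^n_V$ is torsion.\\
b) If $\dim K\le 3$, the kernel of $\cl^n_V$ is torsion, and the kernel of its extension to \'etale motivic cohomology is torsion and divisible.\\
c) If $\dim K\le 3$, $k_0=\F_p$ and the Tate--Beilinson conjecture holds, then $\Ker\cl^n_V$ has finite exponent.
\end{thm}

\begin{cor}\label{cC} Under $\mathrm{TB}(k_0)$, the maps $\cl^n_V\otimes\Q$ are injective for all $n$ and all smooth (resp.\ smooth projective) $K$-varieties $V$ if and only if $\dim K\le 3$.\qed
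\end{cor}

So tame cohomology can be replaced by continuous cohomology in \cite[Th. 5.1]{kahn} exactly when $\dim K\le 3$. It is stated in \cite[Rem. 5.7]{kahn} that this replacement is always possible for projective varieties. By Theorem \ref{tA}, the conclusion of that remark fails for $\dim K\ge 4$; Kahn's theorem itself is not affected.

\subsection{The method} Theorem \ref{tA} rests on two observations.

1) Continuous cohomology may contain nonzero classes which are divisible by every power of $l$, but the product of two such classes is always zero.

2) There is such a class of degree $2$ at the generic point of the product of a modular curve and an elliptic curve with complex multiplication. The reason is that a theta series of high weight is an $l$-adic limit of theta series of weight $2$, and these correspond to divisors.

The product of two copies of this class has degree $4$. It dies in continuous cohomology by 1), and a monodromy argument shows that it survives in tame cohomology.

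The closest earlier result known to me is due to Schoen \cite{schoen} and was completed by Scavia and Suzuki \cite{ss2}: on the cube of the Fermat cubic over $\bar\F_p$, classes of coniveau $0$ can vanish at the generic point modulo every power of $l$. This suggested the present construction. Step 2) combines Soul\'e's twisting of norm compatible systems \cite{soule} with Hida's theory \cite{hida}, in the measure-theoretic form of Greenberg and Stevens \cite{gs}. The non-vanishing argument is modelled on that of Rosenschon and Saito for exterior products \cite{rs}, with monodromy in place of Hodge levels.

\subsection{Contents} Section \ref{s2} collects some lemmas. Section \ref{s3} proves Theorem \ref{tB}, and shows unconditionally that the two cycle class maps have the same rational kernel if $\dim K\le 2$, or if $V$ is projective and $n\le 3$. Section \ref{s4} constructs the divisible classes and Section \ref{s5} proves Theorem \ref{tA}. The codimension obtained there is not explicit. Section \ref{s6} gives an explicit example in some positive characteristics: a $0$-cycle on the sixth power of an elliptic curve.

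\subsection{Notation} The prime $l$ is invertible on all schemes. Cohomology is continuous \'etale cohomology, and with rational coefficients it is the integral one tensored with $\Q$. We use the formalism of $D^b_c(-,\Z_l)$ \cite{bs}. For a variety $X$ over a field $F$, we write $G_F$ for the absolute Galois group, $\bar X$ for the base change to a separable closure $\bar F$, and $\bar x$ for the pull-back to $\bar X$ of a class $x$.

\section{General lemmas}\label{s2}

\subsection{Algebra} A $\Z_l$-module is \emph{reduced} if it has no nonzero divisible submodule. Finitely generated modules and modules of finite exponent are reduced, and the property passes to submodules, extensions and direct sums. Continuous cohomology groups with $\Z_l$-coefficients are reduced, because they are derived $l$-complete (\cite[\S 3.4]{bs}, cf.\ \cite[\S 4]{jann}).

For a $\Z_l$-module $A$, put $l^\infty A=\bigcap_\nu l^\nu A$. We call an element of $A\otimes\Q$ \emph{negligible} if it lies in $(l^\infty A)\otimes\Q$. Rational multiples of homomorphisms preserve negligible elements. A continuous cohomology class with torsion-free coefficients is in $l^\infty H^i$ if and only if it vanishes with coefficients modulo $l^\nu$ for all $\nu$.

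\begin{lemma}\label{lprod} Let $A\times B\to C$ be a bilinear map, with $C$ reduced. Then $ab=0$ for all $a\in l^\infty A$ and $b\in l^\infty B$.
\end{lemma}

\begin{proof} Write $a=l^\nu a_\nu$. The element $la_{\nu+1}-a_\nu$ is killed by $l^\nu$ and $b$ is divisible by $l^\nu$, so $la_{\nu+1}b=a_\nu b$. Hence the $a_\nu b$ generate a divisible submodule, which contains $ab$.
\end{proof}

\begin{lemma}\label{lpid} Let $N$ be a finitely generated module over a principal ideal domain, with a linear action of a group $G$. Then $N^G\to (N/\omega N)^G$ is onto for all but finitely many prime ideals $(\omega)$.
\end{lemma}

\begin{proof} The submodule of $\operatorname{End}(N)$ spanned by the $g-1$ is spanned by finitely many of them, which define a map $\Phi:N\to N^s$. Then $N^G=\Ker\Phi$ and $(N/\omega N)^G=\Ker(\Phi\bmod\omega)$. The map of the lemma is onto as soon as the cokernel of $\Phi$ has no $\omega$-torsion.
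\end{proof}

\subsection{Geometry} Let $E$ be an elliptic curve over a field. The coverings $l^\nu:E\to E$ define a class $\delta\in H^1(E,T_lE)$, which vanishes at the origin. Put $\eta=\Delta_E-0\times E-E\times 0\in CH^1(E\times E)$.

\begin{lemma}\label{lpoinc} Via the Weil pairing, $\cl(\eta)=\pm\delta\times\delta$ in $H^2(E\times E,\Z_l(1))$.
\end{lemma}

\begin{proof} The equality is classical on $\bar E\times\bar E$. Both classes vanish on the two axes. The corresponding direct summand of $R\Gamma(\bar E\times\bar E,\Z_l(1))$ has no cohomology in degrees $<2$, so by Hochschild--Serre such classes are determined by their geometric images.
\end{proof}

\begin{lemma}\label{lmon} Let $F$ be a field with a discrete valuation of residue characteristic $\ne l$, let $I\subset G_F$ be an inertia group, and let $Z$ be a smooth $F$-variety of dimension $d$. There are an open subgroup $G'\subset G_F$ and a finite $G'$-stable filtration of $H^*(\bar Z,\Q_l)$ whose graded pieces are killed by $(g-1)^{2d+1}$ for all $g\in I\cap G'$.
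\end{lemma}

\begin{proof} We may replace $F$ by a finite extension and $Z$ by a smooth alteration. By \cite[Th. 4.1]{dJ} and the weight spectral sequence of a normal crossing compactification, we reduce to smooth projective varieties of dimension $\le d$. For these we may complete $F$, and assume semi-stable reduction by \cite[Th. 6.5]{dJ}. Then $(g-1)^{i+1}$ kills $H^i$ \cite[\S 3]{illusie}.
\end{proof}

\section{The case of Kronecker dimension \texorpdfstring{$\le 3$}{at most 3}}\label{s3}

\subsection{The kernel of \texorpdfstring{$\gamma^n_V$}{gamma}} Let $S$ be a regular integral scheme of finite type over $\Z[1/l]$, with function field $K$, and let $C\in D^b_c(S,\Z_l)$ have lisse cohomology sheaves. The groups $H^i(S,C)$ are finitely generated $\Z_l$-modules by \cite[II.7.1]{milne}. Put $\tilde H^i(K,C)=\varinjlim H^i(U,C)$, where $U$ runs through the dense open subsets of $S$.

\begin{prop}\label{pred} Suppose that $\sH^j(C)=0$ for $j<0$. Then $\tilde H^i(K,C)$ is reduced for $i\le 2$. The same holds for $i=3$ if $\sH^0(C)\otimes\Q$ has weights $\ge -3$ at all closed points.
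\end{prop}

\begin{proof} We use induction on $i$, for all $(S,C)$; the group is $0$ for $i<0$. Absolute purity \cite{fujiwara} gives an exact sequence
\[\varinjlim_Z H^i(S-Z,C)\to \tilde H^i(K,C)\to\bigoplus_{x\in S^{(1)}}\tilde H^{i-1}(\kappa(x),C(-1)),\]
where $Z$ runs through the closed subsets of codimension $\ge 2$. The last term is reduced by induction. For the first, consider the exact sequence
\[H^i(S,C)\to H^i(S-Z,C)\to H^{i+1}_Z(S,C).\]
Stratify $Z$ by regular connected subschemes. By purity, $H^{i+1}_Z(S,C)=0$ for $i\le 2$, and $H^4_Z(S,C)$ embeds in the sum of the groups $H^0(Z',\sH^0(C)(-2))$ over the strata $Z'$ of codimension $2$. Under the hypothesis on weights these groups are torsion, so they are killed by the exponent of the torsion subsheaf of $\sH^0(C)$, which does not depend on $Z$.

In all cases, the image of the first term in $\tilde H^i(K,C)$ is an extension of a module of finite exponent by a finitely generated one. Hence it is reduced.
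\end{proof}

Let $f:\sV\to S$ be a smooth model of $V$ and $C=Rf_*\Z_l(n)$. After shrinking $S$, the sheaves $\sH^j(C)$ are lisse and commute with base change \cite[Th. finitude, 1.9]{sga}, and they have weights $\ge j-2n$ \cite[3.3.5]{weil2}. We have $\tilde H^{2n}(V,\Z_l(n))=\tilde H^{2n}(K,C)$. Write $\sL^a$ for the image in this group of $\tilde H^{2n}(K,\tau_{\le 2n-a}C)$.

\begin{cor}\label{cL4} For any $K$, the group $\Ker\gamma^n_V$ is divisible and contained in $\sL^4$.
\end{cor}

\begin{proof} Divisibility is in \cite[Lemma 3.1]{kahn}; it holds because the two theories agree with finite coefficients. By Proposition \ref{pred} applied to $(\tau_{\ge 2n-3}C)[2n-3]$, the group $\tilde H^{2n}(K,\tau_{\ge 2n-3}C)$ is reduced. So $\Ker\gamma^n_V$ maps to $0$ in it.
\end{proof}

\begin{thm}\label{tunc} a) If $\dim K\le 2$, then $\gamma^n_V$ is injective.\\
b) If $V$ is projective and $n\le 3$, then $\Ker\cl^n_V\otimes\Q=\Ker\tcl^n_V\otimes\Q$ for any $K$.
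\end{thm}

\begin{proof} a) Small affine models of $K$ have $l$-cohomological dimension $\le 3$, after adjoining $\sqrt{-1}$ in characteristic $0$. So $\sL^4$ has finite exponent, and its divisible subgroup $\Ker\gamma^n_V$ is $0$.

b) We may assume $K$ infinite and $V$ connected of dimension $\ge n$. We use rational coefficients. By Corollary \ref{cL4}, it is enough to show that $\tcl^n_V(z)\in\sL^a$ implies $\tcl^n_V(z)\in\sL^{a+1}$ when $n<a\le 2n$. Put $b=2n-a<n$, and let $V'\subset V$ be a smooth linear section of dimension $b$. The Leray spectral sequences of smooth projective models of $V$ and $V'$ degenerate \cite{degen}. By the hard Lefschetz theorem \cite[4.1.1]{weil2}, $H^b(\bar V)\to H^b(\bar V')$ is a split injection of Galois modules. So restriction to $V'$ is injective on $\sL^a/\sL^{a+1}$. But $CH^n(V')=0$.
\end{proof}

\subsection{Open varieties over the prime field} The next d\'evissage uses the methods of \cite[\S\S 7, 9, 12]{jann2}; see \cite{lewis} for a Hodge-theoretic counterpart.

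\begin{prop}\label{popen} Under $\mathrm{TB}(k_0)$, the map
\[CH^n(U)\otimes\Q_l\to H^{2n}(U,\Q_l(n))/\Fil^{e+1}\]
is injective for every smooth $k_0$-variety $U$.
\end{prop}

\begin{proof} Pull-back to a smooth alteration is injective on rational Chow groups. By \cite[Th. 4.1]{dJ}, we may therefore assume that $U=P-Z$, with $P$ smooth projective and $Z$ a strict normal crossing divisor. Let $i:Z'\to P$ be the disjoint union of the components of $Z$. By weights, $N=\Ker(H^*(\bar P)\to H^*(\bar U))$ is the image of $i_*$, and the Galois invariants of $H^{2n}_{\bar Z}(\bar P)(n)$ lie in the image of $H^{2n-2}(\bar Z')(n-1)$. By (i) and (ii), these invariants are classes of cycles on $Z'$. For the same reason, there is a $\Q_l$-correspondence $g$ from $P$ to $Z'$ such that $\pi=i_*g$ acts on $H^*(\bar P)$ as a projector with image $N$.

Let $z\in CH^n(P)\otimes\Q_l$ be such that $\cl(z_{|U})\in\Fil^{e+1}$. Applying $1-\pi$ does not change $z_{|U}$, so we may assume $z$ homologically trivial. If $e=0$, then $z=0$ by (iii). If $e=1$, consider the exact sequence
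\[0\to (H^{2n-1}(\bar P)/N)(n)\to H^{2n-1}(\bar U)(n)\to H^{2n}_{\bar Z}(\bar P)(n)\to H^{2n}(\bar P)(n).\]
The Abel--Jacobi class of $z$ dies in $H^1(k_0,H^{2n-1}(\bar U)(n))$. Modulo $N$, it is therefore the boundary of the class of a cycle $w$ on $Z'$ with $i_*w$ homologically trivial. This boundary is, up to sign, the Abel--Jacobi class of $i_*w$ modulo $N$ \cite[9.4]{jann2}. As $1-\pi$ kills $N$, the cycle $(1-\pi)(z\pm i_*w)$ has trivial Abel--Jacobi class for a suitable sign. It is $0$ by (iii), and it restricts to $z_{|U}$.
\end{proof}

\subsection{Proof of Theorem \ref{tB}} Let $z\in CH^n(V)\otimes\Q_l$. Extend it to a smooth model $f:U\to S$ of $V$, where $S$ is now a smooth affine $k_0$-variety with function field $K$. If $\tcl^n_V(z)=0$, the class of $z$ on $U$ vanishes after shrinking $S$, and a) follows from Proposition \ref{popen}.

Suppose that $\cl^n_V(z)=0$ and $\dim K\le 3$. By Corollary \ref{cL4}, after shrinking $S$ the class of $z$ on $U$ comes from $H^{2n}(S,\tau_{\le 2n-4}Rf_*\Q_l(n))$. Since $S$ is affine of dimension $\le 3-e$, the complex $R\Gamma(\bar S,\tau_{\le 2n-4}Rf_*\Q_l(n))$ lies in degrees $\le 2n-1-e$. So the class belongs to $\Fil^{e+1}$, and $z=0$ by Proposition \ref{popen}. The rest of b) follows from \cite[Lemma 3.1]{kahn}: \'etale motivic cohomology agrees rationally with the Chow group, and its cycle class map has divisible kernel.

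Finally, under the Tate--Beilinson conjecture the torsion of $CH^n(V)$ has finite exponent \cite[Th. 5.1 a)]{kahn}, whence c).\qed

\section{Divisible classes from theta series}\label{s4}

\subsection{The set-up} Fix a characteristic $p\ge 0$ different from $l$. Choose a prime $D\equiv -1\pmod{8l}$, with $D\equiv-1\pmod{8lp}$ if $p>0$. Then $l=\lambda\bar\lambda$ splits in $L=\Q(\sqrt{-D})$, and so does $p$ if $p>0$. Let $k_1\supset L$ be a number field, and $E/k_1$ an elliptic curve with complex multiplication by $O_L$ whose $D$-torsion is rational. It has good reduction away from $D$.

If $p=0$, put $k=k_1$. If $p>0$, let $k$ be the residue field of $k_1$ at a place above $p$, and write again $E$ for the reduction, which is ordinary. Put $G=G_k$. We have $T_lE=T_\lambda\oplus T_{\bar\lambda}$ and $T_\lambda\otimes T_{\bar\lambda}\simeq\Z_l(1)$; accordingly $\delta=\delta_\lambda+\delta_{\bar\lambda}$. For $\mu\in\{\lambda,\bar\lambda\}$, let $V_\mu^a$ be the $a$-th tensor power of $V_\mu=T_\mu\otimes\Q$. The character $V_\lambda\otimes V_{\bar\lambda}^{-1}$ of $G$ has infinite order.

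Let $Y/k$ be the affine modular curve classifying elliptic curves with a basis $(P,Q)$ of their $D$-torsion of given Weil pairing. Let $\sE\to Y$ be the universal curve and $\sH$ its relative $H^1$ with coefficients $\Z_l$. The geometric monodromy group of $\sH$ is $SL_2(\Z_l)$ (by Igusa's theorem if $p>0$). For $r>0$, the only geometric cohomology group of $\Sym^r\sH\otimes\Q$ is thus
\[H_r=H^1(\bar Y,\Sym^r\sH)\otimes\Q,\]
and for any $G$-lattice $A$ we may identify
\[H^1(Y,\Sym^r\sH\otimes A)=(H^1(\bar Y,\Sym^r\sH)\otimes A)^G.\]

The group $SL_2(\Z/D)$ acts on $(Y,\sE)$. We shall use the classical twisting operator
\[\rho=\sum_{a\in(\Z/D)^*}\Big(\frac aD\Big)(u^a)^*,\qquad u=\begin{pmatrix}1&1\\0&1\end{pmatrix}.\]
For a prime $q\ne D,p$, the isogenies $\varphi$ of degree $q$, with the level structure $(\varphi P,q^{-1}\varphi Q)$ on their target, form a finite \'etale correspondence on $Y$. It defines the Hecke operator $T(q)=pr_{1*}\varphi^*pr_2^*$ \cite[\S 3]{deligne}.

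\subsection{A twisted tower} Put $\sT=\sH\otimes T_\lambda$, and call a section of $\sT$ or $\sT/l^\nu$ primitive if it is nonzero modulo $l$. Let $p_\nu:Y_\nu\to Y$ be the finite \'etale covering of primitive sections of $\sT/l^\nu$, with its tautological section $t_\nu$. The curve $Y_\nu$ is geometrically connected, and $SL_2(\Z/D)$ acts on it. Over a finite extension of $k$ it is the modular curve of level $\Gamma(D)\cap\Gamma_1(l^\nu)$.

Let $\sD=\Z_l[[\sT-l\sT]]$ be the module of measures on the primitive vectors. It is a profinite $\pi_1(Y)$-module, the inverse limit of the $\sD_\nu=p_{\nu*}\Z/l^\nu$. As $\bar Y$ is an affine curve, $H^1(\bar Y,-)$ is right exact and commutes with inverse limits on such modules. Put
\[M=H^1(\bar Y,\sD)=\varprojlim H^1(\bar Y_\nu,\Z_l).\]
For $r>0$, the map $[t]\mapsto t^r$ induces the moment map
\[m_r:M\to H^1(\bar Y,\Sym^r\sT),\qquad m_r(x)\equiv p_{\nu*}(t_\nu^r\cup x_\nu)\pmod{l^\nu}.\]
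It commutes with $G$, with $SL_2(\Z/D)$ and with the $T(q)$ for $q\ne l$.

\begin{prop}\label{pdiv} Let $x\in(M\otimes T_\lambda)^G$ and $c=\rho\, m_r(x)\in H^1(Y,\Sym^r\sT\otimes T_\lambda)$. For any field $F\supset k$ and any $s\in(Y\times E)(F)$, the class $s^*(c\times\delta_{\bar\lambda})$ is negligible.
\end{prop}

\begin{proof} Fix $\nu$, and let $J$ be the Jacobian of the smooth completion of $Y_\nu$. View $x_\nu$ in $H^1(\bar Y_\nu,T_lE)^G$. Its residues at the cusps vanish, since $T_lE(-1)$ has no invariants under open subgroups of $G$. By the theorems of Tate and Faltings \cite{tate66,faltings},
\[x_\nu\in\Hom_G(T_lJ,T_lE)=\Hom_k(J,E)\otimes\Z_l.\]
Choose $h\in\Hom_k(J,E)$ congruent to $x_\nu$ modulo $l^\nu$. The coefficients of $\rho$ add up to $0$, so
\[\phi(y)=h\Big(\sum_a\Big(\frac aD\Big)[u^ay]\Big)\]
defines a $k$-morphism $\phi:Y_\nu\to E$. The geometric image of $\phi^*\delta$ is $\rho x_\nu$ modulo $l^\nu$. Therefore $c\bmod l^\nu$ and
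\[c_\nu=p_{\nu*}(t_\nu^r\cup\phi^*\delta)\in H^1(Y,\Sym^r\sT\otimes E[l^\nu])\]
have the same geometric image. By Hochschild--Serre, their difference is killed by the order $m$ of the finite group $H^0(\bar Y,\Sym^r\sH\otimes\Q_l/\Z_l)$, which does not depend on $\nu$.

Under the Weil pairing, $c\times\delta=c\times\delta_{\bar\lambda}$. By Lemma \ref{lpoinc}, we get on $Y\times E$
\[m\,c\times\delta_{\bar\lambda}\equiv\pm m\,(p_\nu\times 1)_*\big(t_\nu^r\cup(\phi\times1)^*\cl(\eta)\big)\pmod{l^\nu}.\]
The fibre of $p_\nu\times 1$ above $s$ is a finite $F$-scheme, on which the Chern class of any line bundle vanishes. So $m\,s^*(c\times\delta_{\bar\lambda})$ vanishes modulo $l^\nu$ for all $\nu$.
\end{proof}

\subsection{The ordinary part} We prove the little we need of Hida's theory, so as to have it for all $l$ and at our level.

The algebra $\Lambda=\Z_l[[1+l^2\Z_l]]\simeq\Z_l[[X]]$ acts on $\sD$ through homotheties. The elements $\omega_r=[1+l^2]-(1+l^2)^r$ generate distinct prime ideals of the principal ideal domain $\Lambda\otimes\Q$. The map $[t]\mapsto t^r\otimes[t\bmod l^2]$ from $\sD/\omega_r$ to $\Sym^r\sT\otimes p_{2*}\Z_l$ induces
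\[m'_r:M/\omega_r\to H^1(\bar Y_2,\Sym^r\sT),\]
and $m_r$ is $m'_r$ followed by the trace.

If $\varphi$ has degree $l$, then $\varphi^*(a,b)=(a,lb)$ in suitable bases of $\sT$. So for a primitive $t$, exactly one of $\varphi^*t$ and $\varphi^*t/l$ is a primitive vector. Define $\U:M\to M$ like $T(l)$, sending $[t]$ to $[\varphi^*t]$ in the first case and to $0$ in the second. Define $\U'$ by sending $[t]$ to $0$ in the first case and to $[\varphi^*t/l]$ in the second. Then
\begin{equation}\label{eU}
T(l)\,m_r=m_r(\U+l^r\U').
\end{equation}
The operator $\U$ commutes with $\Lambda$, with $G$, with the $T(q)$ for $q\ne l$ and with the diagonal matrices of $SL_2(\Z/D)$. It acts compatibly on the finite groups $H^1(\bar Y,\sD_\nu)$, so $\U^{n!}$ converges to a projector. On the image $M^\ord$ of this projector, $\U$ is invertible.

\begin{lemma}\label{lord} Let $r>0$.\\
a) The kernel of $m'_r$ on $M^\ord/\omega_r$ is finite, and $M^\ord$ is a finitely generated $\Lambda$-module.\\
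b) Let $H'$ be a $T(l)$-equivariant quotient of $H_r\otimes V_\lambda^r$ on which the eigenvalues of $T(l)$ are $l$-adic units. Then $m_r$ maps $M^\ord\otimes\Q$ onto $H'$.
\end{lemma}

\begin{proof} The $r$-th powers of the vectors of a nonempty open subset of $\Z_l^2$ span $\Sym^r\Q_l^2$. So the maps of coefficients defining $m_r$ and $m'_r$ have finite cokernels.

a) Let $\sK\subset\sD/\omega_r$ be the kernel of the second map. The image of $H^1(\bar Y,\sK)$ has finite index in $\Ker m'_r$; let us show that it meets $M^\ord/\omega_r$ trivially. For $\nu\ge 2$, the operator $\U^\nu$ is given by the correspondence of chains of $\nu$ isogenies of degree $l$. Let $\varphi$ be the composite of a chain. If $\varphi^*$ is divisible by $l$, it acts on measures by $0$. Otherwise $\varphi^*(a,b)=(a,l^\nu b)$ in suitable bases, and the image of a measure $\sigma$ in $\sD_\nu/\omega_r$ is
\[\sum_{w}w^{-r}\Big(\int_{a\equiv w\ (l^2)}a^r\,d\sigma\Big)[(w,0)],\]
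where $w$ runs through representatives of $(\Z/l^2)^*$. This is $0$ if $\sigma\in\sK$. So $\U^\nu$ kills the image of $H^1(\bar Y,\sK)$ in $H^1(\bar Y,\sD_\nu/\omega_r)$, whereas it is injective on the ordinary part of that group. Passing to the limit over $\nu$ gives the claim.

It follows that $M^\ord/\omega_r$ is finitely generated over $\Z_l$. As $M^\ord$ is compact, the topological Nakayama lemma gives the second assertion.

b) The image $B$ of $M$ in $H'$ is a lattice. By \eqref{eU} it is stable under $T(l)$, and $M\to B/l$ intertwines $\U$ and $T(l)$. Since $T(l)$ is invertible on $B/l$, the module $M^\ord$ maps onto $B/l$, hence onto $B$.
\end{proof}

\subsection{Theta series}

\begin{lemma}\label{ltheta} Let $r>0$ be even. There is a polynomial $e_r$, with rational coefficients, in the $T(q)$ $(q\ne D,l,p)$ and the diagonal matrices, with the following properties.\\
a) It acts on $H^1(\bar Y_2,\Sym^r\sH)\otimes\Q$, hence on $H_r$, as a projector whose image is a semi-simple $G$-module.\\
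b) The space $e_rH_r$ comes from cohomology with compact supports, and the eigenvalues of $T(l)$ on it are $l$-adic units.\\
c) The spaces $C_\mu=(e_rH_r\otimes V_\mu^{r+1})^G$ are nonzero, and
\[e_rH_r=(C_\lambda\otimes V_\lambda^{-r-1})\oplus (C_{\bar\lambda}\otimes V_{\bar\lambda}^{-r-1}).\]
d) There is a square root $\theta\in\Q_l$ of $-D$ such that $\rho$ acts by $\theta$ on $C_\lambda$ and by $-\theta$ on $C_{\bar\lambda}$.
\end{lemma}

\begin{proof} The cohomology groups involved do not change under specialisation to characteristic $p$ \cite[\S\S 4, 5]{deligne}, and the two characters in c) remain distinct. So we may assume $k=k_1$.

Let $\chi$ be the quadratic character of $(O_L/\sqrt{-D})^*$. As $\chi(-1)=-1$ and $O_L^*=\{\pm1\}$, there is a Hecke character $\psi$ of conductor $\sqrt{-D}$ with $\psi((\alpha))=\chi(\alpha)\alpha^{r+1}$. Its theta series
\[f(\tau)=\sum_{\mathfrak a}\psi(\mathfrak a)e^{2\pi iN(\mathfrak a)\tau}=\sum_n a_ne^{2\pi in\tau}\]
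is a newform of weight $r+2$ on $\Gamma_0(D^2)$, whose Galois representation is induced from $\psi$ \cite[\S\S 3, 4]{ribet}. Its Galois conjugates $f^\sigma$ are of the same kind.

The substitution $\tau\mapsto\tau/D$ identifies forms on $\Gamma_0(D^2)$ with forms on $\Gamma(D)$ invariant under the diagonal matrices. These matrices and the $T(q)$ generate a commutative semi-simple $\Q$-algebra of endomorphisms of the Betti cohomology of $Y_2$. Let $e_r$ represent its idempotent for the systems of eigenvalues of the $f^\sigma$. On an open subgroup of $G$, the image of $e_r$ is a sum of copies of the representations attached to the $f^\sigma$, whence a). By multiplicity one, the complexified Betti realisation of $e_rH_r$ is spanned by the Eichler--Shimura classes of the $f^\sigma(\tau/D)$ and their complex conjugates. These are cuspidal. Moreover $a_l=\psi(\lambda)+\psi(\bar\lambda)$, and at each place above $l$ exactly one of the two terms is a unit. This gives b).

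Let $v\nmid Dl$ be a place of $k_1$. The Frobenius endomorphism $\pi_v\in O_L$ of $E$ generates $N_{k_1/L}v$ and is congruent to $1$ modulo $D$. So $\psi(N_{k_1/L}v)=\pi_v^{r+1}$. The same holds for the characters of the $f^\sigma$, and c) follows by \v Cebotarev.

Finally, $a_n=0$ unless $(\frac nD)=1$. By the evaluation of the quadratic Gauss sum, $\rho$ multiplies all the $f^\sigma(\tau/D)$ by one and the same square root of $-D$, and their complex conjugates by its opposite. So $\rho$ preserves $e_rH_r$, and acts by opposite scalars $\pm\sqrt{-D}\in k_1$ on the two Hodge graded pieces of its de Rham realisation. At a place of $k_1$ above $\lambda$, the character $V_{\bar\lambda}$ is unramified and $V_\lambda$ is an unramified twist of $\Q_l(1)$. Hence the decomposition in c) induces the Hodge--Tate decomposition, whose two summands are identified with the Hodge graded pieces compatibly with $e_r$ and $\rho$ \cite{faltings2}. This gives d).
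\end{proof}

\begin{thm}\label{tdiv} For all but finitely many even $r>0$, the following holds: for $\mu\in\{\lambda,\bar\lambda\}$, $c\in C_\mu$ and any field-valued point $s$ of $Y\times E$, the class $s^*(c\times\delta_{\bar\mu})$ is negligible.
\end{thm}

\begin{proof} By symmetry, take $\mu=\lambda$. The module $N=M^\ord\otimes V_\lambda$ is finitely generated over $\Lambda\otimes\Q$. By Lemma \ref{lpid}, we may assume that $N^G\to(N/\omega_r)^G$ is onto. By Lemmas \ref{lord} a) and \ref{ltheta} a), $e_r$ acts on $N/\omega_r$ as a projector with semi-simple image. By Lemmas \ref{lord} b) and \ref{ltheta} b), $m_r$ maps this image onto $e_rH_r\otimes V_\lambda^{r+1}$. Taking invariants, we get $C_\lambda\subset m_r(N^G)$.

The $\Z_l$-torsion of $M^\ord$ has finite exponent, so a nonzero multiple of $c$ is of the form $m_r(x)$ with $x\in(M\otimes T_\lambda)^G$. As $\rho c=\theta c$, we conclude by Proposition \ref{pdiv}.
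\end{proof}

\section{The counterexample: Kronecker dimension \texorpdfstring{$\ge 4$}{at least 4}}\label{s5}

\subsection{A family of cycles}\label{s5.1} Let $r$ be as in Theorem \ref{tdiv}. Let $\sA\to Y$ be the $r$-fold fibre power of $\sE$, and $W$ its smooth projective compactification, which has good reduction away from $D$ \cite[\S 5]{deligne}. Let $\varepsilon\in\Q[\{\pm1\}^r\rtimes\mathfrak S_r]$ be the projector for the character which is the product on $\{\pm1\}^r$ and the sign on $\mathfrak S_r$. It cuts out $\Sym^r\sH\otimes\Q[-r]$ in the total direct image of $\Q_l$ under $\sA\to Y$, cf.\ \cite[\S 1]{scholl}. In this way we view classes on $Y$ with coefficients in $\Sym^r\sH$ as classes on $\sA$, and
\begin{equation}\label{eeps}
\varepsilon R\Gamma(\bar\sA,\Q_l)=H_r[-r-1].
\end{equation}

The operators $e_r$ and $\rho$ lift to combinations of finite \'etale correspondences on $\sA$ which commute with $\varepsilon$. Let $\Gamma\subset\sA\times W$ be the graph of the inclusion, and put
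\[\xi=e_r\varepsilon[\Gamma]\in CH^{r+1}(\sA\times W)\otimes\Q,\]
the operators acting on the first factor. By \eqref{eeps}, the $\varepsilon$-part of $H^{2r+2}(\sA\times W,\Q_l(r+1))$ is $H^{r+1}(W,H_r(r+1))$, and $e_r$, $\rho$ act on it through $H_r$. Choose a basis $(c_{\mu,i})$ of $C_\mu$. By Lemma \ref{ltheta} c), $\cl(\xi)=\xi_\lambda+\xi_{\bar\lambda}$ with
\[\xi_\mu=\sum_ic_{\mu,i}\times w_{\mu,i},\qquad w_{\mu,i}\in H^{r+1}(W,V_{\bar\mu}^{r+1}).\]
By Poincar\'e duality on $W$, the geometric class of $\xi$ is the map $H^{r+1}(\bar W)\to e_rH_r$ given by restriction followed by $e_r\varepsilon$. It is onto by Lemma \ref{ltheta} b). Hence, for each $\mu$, \emph{the classes $\bar w_{\mu,i}$ are linearly independent}.

By Lemma \ref{lpoinc}, $\cl(\eta)=\eta_\lambda+\eta_{\bar\lambda}$ with $\eta_\mu=\pm\delta_{\bar\mu}\times\delta_\mu$. Let $\iota=\pm\sqrt{-D}$ be the endomorphism of $E$ acting by $\theta$ on $T_{\bar\lambda}$, hence by $-\theta$ on $T_\lambda$. On $\sX_r=\sA\times W\times E\times E$, put
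\[z_r=D\,\xi\times\eta-\rho\xi\times(\iota\times1)^*\eta\in CH^{r+2}(\sX_r)\otimes\Q.\]
By Lemma \ref{ltheta} d), the mixed terms cancel and
\begin{equation}\label{ez}
\cl(z_r)=2D(\xi_\lambda\times\eta_\lambda+\xi_{\bar\lambda}\times\eta_{\bar\lambda}).
\end{equation}
We regard $\sX_r$ as a smooth projective scheme over $Y\times E$, through $\sA$ and the first copy of $E$. When \eqref{ez} is expanded, each term has a factor $c_{\mu,i}\times\delta_{\bar\mu}$ coming from the base. So Theorem \ref{tdiv} gives:

\begin{prop}\label{pneg} On the fibre of $\sX_r$ at any field-valued point of $Y\times E$, the class of $z_r$ is negligible.\qed
\end{prop}

\subsection{Exterior products} Let $F\supset k$ be a field. We call $y\in Y(F)$ \emph{good} (for $r$) if
\begin{itemize}
\item[(1)] every open subgroup of $G_F$ acts irreducibly on $\Sym^r\sH_y\otimes\Q$;
\item[(2)] $y^*c_{\lambda,1}\ne 0$;
\item[(3)] $F$ has a discrete valuation, of residue characteristic $\ne l$, at which $W_F$ and $E_F$ have good reduction and $j(\sE_y)$ has a pole.
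\end{itemize}

\begin{lemma}\label{lgood} a) For any extension $k'/k$, the generic point of $Y_{k'}$ is good.\\
b) If $p=0$, there is a good point with values in a number field.
\end{lemma}

\begin{proof} a) The image of $G_F$ in the fundamental group of $Y_{k'}$ contains the geometric fundamental group, which gives (1) and (2). For (3), use a cusp.

b) The class $c_{\lambda,1}$ defines a non-split extension of lisse sheaves. Let $\Pi$ be the image of $\pi_1(Y)$ acting on the direct sum of this extension and $\sH$. It is a compact $l$-adic Lie group, so its Frattini subgroup $\Phi$ is open \cite[\S 10.6]{serre}. Let $Y'\to Y$ be the connected covering with group $\Pi/\Phi$, and let $q\nmid Dl$ be a prime. By Hilbert's irreducibility theorem \cite[Ch. 9]{serre}, there is an integer $m\ne0$ such that the fibre of $j:Y'\to\mathbf A^1_k$ at $1/qm$ is a single point. Let $y$ be its image in $Y$ and $F=k(y)$. Then $G_F$ maps onto $\Pi/\Phi$, hence onto $\Pi$. This gives (1) and (2), and (3) holds at any place above $q$.
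\end{proof}

\begin{lemma}\label{lnv} Let $y\in Y(F)$ be good, $Z$ a smooth $F$-variety of dimension $d<r/2$, and $x\in H^a(Z,\Q_l(b))$ a class with $\bar x\ne0$. Then $y^*\xi_\lambda\times x$ is nonzero on $\sA_y\times_F W_F\times_F Z$.
\end{lemma}

\begin{proof} Put
\[A=\Sym^r\sH_y\otimes V_\lambda^{r+1},\qquad B=H^{r+1+a}(\overline{W_F\times Z},V_{\bar\lambda}^{r+1}(b)).\]
The classes $\bar w_{\lambda,i}\times\bar x$ are a basis of a trivial subrepresentation $B_0\subset B$. In the $\varepsilon$-part of the Hochschild--Serre spectral sequence, our class lies in $\Fil^1$. We have $\Fil^1/\Fil^2\subset H^1(F,A\otimes B)$, and the image of the class there is
\[\sum_iy^*c_{\lambda,i}\otimes(\bar w_{\lambda,i}\times\bar x).\]
This sum is nonzero in $H^1(F,A\otimes B_0)$ by (2). Suppose that it dies in $H^1(F,A\otimes B)$. Then $(A\otimes B/B_0)^{G_F}\ne0$, so by (1) the dual $A^\vee$ is a subquotient of $B$.

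The inertia group of the valuation in (3) acts trivially on $H^*(\bar W)$ and on the $V_\mu$. By Lemma \ref{lmon} and (1), $(g-1)^{2d+1}$ therefore kills $A^\vee$ for all $g$ in an open subgroup of inertia. But $\sE_y$ is potentially a Tate curve, so some such $g$ acts on $\sH_y$ as a nontrivial unipotent element. It has a Jordan block of size $r+1>2d+1$ on $A^\vee$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{tA}} Choose $r>8$ and $r'>4r+12$, both as in Theorem \ref{tdiv}, and mark the objects attached to $r'$ with a prime. By Lemma \ref{lgood}, there is a point $y'\in Y(F)$ which is good for $r'$, where $F$ is a \emph{global} field: $F=k(Y)$ if $p>0$, a number field if $p=0$. Consider the smooth projective morphism
\[\sX=y'^*\sX_{r'}\times_F(\sX_r)_F\longrightarrow S=(E\times Y\times E)_F\]
and the cycle $\zeta=y'^*z_{r'}\times z_r$ on $\sX$. The field $K_1=F(S)$ has Kronecker dimension $4$. Let $X_1/K_1$ be the generic fibre. There are three steps.

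\smallskip
1) \emph{A nonzero multiple of $\zeta$ is killed by $\cl_{X_1}$.} By Proposition \ref{pneg}, suitable multiples of the two factors of $\zeta$ are integral cycles whose classes on $X_1$ are divisible by all powers of $l$. The product of these classes is $0$ by Lemma \ref{lprod}.

\smallskip
2) \emph{The rational class $\tcl_{X_1}(\zeta)$ is nonzero.} It suffices to show that the rational class of $\zeta$ is nonzero above every dense open subset $U\subset S$. The inverse image of $U$ is $\sA'_{y'}\times W'_F\times Z'$, where $Z'$ is open in $(\sX_r\times E\times E)_F$ and has dimension $2r+6$. By \eqref{ez}, the class of $\zeta$ is a sum of four terms. The endomorphism $\iota$ acts above $U$ through each of the two copies of $E$ in the fibres, and the four terms are eigenvectors with distinct pairs of eigenvalues. So it is enough to prove that
\[y'^*\xi'_\lambda\times x'\ne0,\quad\text{where } x'=(\xi_\lambda\times\eta_\lambda\times\eta_\lambda)_{|Z'}.\]

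Since $r'>2\dim Z'$, Lemma \ref{lnv} reduces us to showing that $\bar x'\ne0$. Restrict $\bar x'$ to the fibre of $\bar Z'$ above the generic point $y$ of $Y_{\bar F}$. This fibre is $\sA_y\times W\times Z$, where $Z=U_y\times E\times E$ and $U_y$ is a dense open subset of $E\times E$ over $\bar F(Y)$. The point $y$ is good for $r$, and $r>2\dim Z$. A second application of Lemma \ref{lnv} reduces us to showing that $\eta_\lambda\times\eta_\lambda$ is nonzero on $\bar Z$, that is, that $\delta_{\bar\lambda}\times\delta_{\bar\lambda}$ is nonzero on $\bar U_y$.

The kernel of $H^2(\bar E\times\bar E,\Q_l(1))\to H^2(\bar U_y,\Q_l(1))$ is spanned by divisor classes. The N\'eron--Severi group of $\bar E\times\bar E$ is already defined over $\bar k$, and $G$ acts on it through a finite quotient. But the line corresponding to $\delta_{\bar\lambda}\times\delta_{\bar\lambda}$ is the character $V_{\bar\lambda}^{-2}(1)=V_\lambda\otimes V_{\bar\lambda}^{-1}$, of infinite order. So it is not in the kernel.

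\smallskip
3) \emph{Passing to $K$.} Take $p=\operatorname{char}K$. Let $K_0$ be the purely transcendental extension of $k_0$ of Kronecker dimension $4$. It embeds in $K$, and we can write $K_1$ as a finite separable extension of $K_0$. Then $X_1$ is a smooth projective $K_0$-scheme, with the same Chow groups and the same two cohomologies. Embed it with codimension $\ge2$ in a projective space over $K_0$, and let $X_0$ be the blow-up of this space along $X_1$. It is geometrically connected. By 1), 2) and the blow-up formula, it carries an integral cycle $z$ with $\cl(z)=0$ and $\tcl(z)$ of infinite order.

Let $X=X_0\otimes_{K_0}K$. Clearly $\cl(z_K)=0$. Suppose that $\tcl(z_K)$ is torsion. Spread out $(X_0,z)$ over a model $S_0$ of $K_0$; the class of $z$ becomes torsion after a dominant base change $S_1\to S_0$ of finite type. A closed point of the generic fibre of $S_1$ spreads out to an $S_1$-scheme which is finite and flat over a dense open subset of $S_0$. Taking the trace, we find that $\tcl(z)$ is torsion, a contradiction.\qed

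\begin{rque} The variety $X$ so obtained is $K$-rational.
\end{rque}

\section{An explicit \texorpdfstring{$0$}{0}-cycle}\label{s6}

Let now $E$ be the Fermat cubic over $k=\F_p$, with $p\equiv1\pmod3$; it is an ordinary elliptic curve. For all $l>3$ different from $p$, Scavia and Suzuki \cite[Th. 1.1]{ss2}, building on \cite{schoen}, proved that
\begin{equation}\label{enr}
H^3_{\mathrm{nr}}(\bar k(E^3)/\bar k,\Q_l/\Z_l(2))=0.
\end{equation}
This result is used only in the present section. Let $K=k(E^6)$, and let $x_1,\dots,x_6\in E(K)$ be the projections.

\begin{thm}\label{tE6} For every $l>3$ different from $p$, the $0$-cycle
\[z=([x_1]-[0])\times\dots\times([x_6]-[0])\in CH^6(E^6_K)\]
satisfies $\cl^6(z)=0$, while $\tcl^6(z)$ has infinite order.
\end{thm}

\begin{proof} By Lemma \ref{lpoinc}, $\cl^6(z)=\pm\tau\cup\tau'\cup\delta^{\times6}$, where
\[\tau=x_1^*\delta\cup x_2^*\delta\cup x_3^*\delta,\qquad\tau'=x_4^*\delta\cup x_5^*\delta\cup x_6^*\delta\]
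belong to $H^3(K,T_lE^{\otimes3})$. Put $F=\bar k(E^3)$. By the Merkurjev--Suslin theorem, $H^2(F,\Z/l^\nu(2))=K_2(F)/l^\nu$. Hence $H^3(F,\Z/l^\nu(2))$ injects into $H^3(F,\Q_l/\Z_l(2))$, and $H^3(F,\Z_l(2))=\varprojlim H^3(F,\Z/l^\nu(2))$. By \eqref{enr}, the map $H^3(\bar E^3,\Z_l)\to H^3(F,\Z_l)$ is therefore zero. So $\tau$ and $\tau'$ vanish over $\bar kK$.

The complex $R\Gamma(K,-)$ is the homotopy fibre of $1-\mathrm{Frob}$ on $R\Gamma(\bar kK,-)$, and the boundary map $\partial$ is $H^*(K,-)$-linear. Thus $\tau=\partial b$ for some $b$, and $\tau\cup\tau'=\partial(b\cup\tau'_{\bar kK})=0$.

For the second assertion, it suffices by Lemma \ref{lpoinc} and the K\"unneth formula to see that $H^1(\bar E,\Q_l)^{\otimes6}$ has nonzero image in $H^6(\bar U,\Q_l)$ for every dense open $U\subset E^6$. By \cite{dJ} and weights, the kernel of $H^6(\bar E^6)\to H^6(\bar U)$ is a sum of Gysin images of groups $H^4(\bar Z)(-1)$ with $Z$ smooth projective. The eigenvalues of geometric Frobenius on this kernel are thus divisible by $p$. As $E$ is ordinary, one eigenvalue on $H^1(\bar E)^{\otimes 6}$ is not.
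\end{proof}

\begin{qn} What is the least $n$ for which $\Ker\cl^n_X\otimes\Q\ne\Ker\tcl^n_X\otimes\Q$ for some smooth projective $X$ over a finitely generated field? By Theorems \ref{tunc} b) and \ref{tE6} it is $4$, $5$ or $6$; I have not been able to decide which.
\end{qn}

\end{document}
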